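\documentclass[letterpaper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\Gr}{\operatorname{Gr}}

\title{Holomorphic Forms on Moduli Spaces of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of stable curves of genus $g$, with any
number of markings, has no nonzero holomorphic $p$-form for $0<p<3g/2$.
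Harer stability gives this only for $p\le 2(g-1)/3$. As a corollary, the
Gromov--Witten classes of every target have no extreme Hodge components in
this range.
\end{abstract}

\maketitle
\tableofcontents

\part{Statement and reduction}

\section{Introduction}

\subsection{Background}
Gromov--Witten theory can be studied through numbers or through cycles. For
numbers, the organizing statement is the Virasoro conjecture. It was proved
for target curves by Okounkov--Pandharipande \cite{OP} and for orbifold
curves by Hu--Jin--Ke--Lu--Tseng--Wu \cite{HJKLTW}. A preprint of Liu--Wang
\cite{LW} proposes a proof for every smooth projective variety.

For cycles, the organizing statement is the conjecture of
Levine--Pandharipande \cite{LP}, strengthened in \cite{ABPZ}, that all
Gromov--Witten classes are tautological in $H^*(\bM_{g,n})$. It holds for
curves \cite{Ja}, for complete intersections \cite{ABPZ}, and for targets
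with suitable degenerations \cite{MR}. It is open in general.

Holomorphic forms are the basic source of non-tautological behavior.
Graber--Pandharipande \cite{GP} used the $11$-form on $\bM_{1,11}$ to find
non-tautological algebraic classes, and Pandharipande--Zvonkine \cite{PZ}
used it to build a non-tautological cohomological field theory. By Mumford's
method \cite{Mu}, holomorphic forms also obstruct rational equivalence of
zero-cycles. One therefore wants to know in which degrees they occur.

Two kinds of answer are available. In small degree, the inductive method of
Arbarello--Cornalba \cite{AC} works for all $g$ and $n$; for instance, there
are no holomorphic $p$-forms for $1\le p\le10$ \cite{BFP,CLP}. In large
degree, the best range known to us is $0<p\le 2(g-1)/3$, which follows from
Harer stability \cite{Ha1,Bo} and the description of the stable cohomology
\cite{MW,Lo2}. This paper raises the slope from $2/3$ to $3/2$.

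\subsection{Holomorphic forms}
We work over $\C$ and take cohomology with complex coefficients. For a finite
set $N$ of markings, put
\[
 F^p_{h,N}=H^0(\bM_{h,N},\Omega^p)=H^{p,0}(\bM_{h,N}),
 \qquad F_{h,N}=\bigoplus_pF^p_{h,N}.
\]
These spaces satisfy the K\"unneth formula, and $F_{0,N}=\C$. Pullback along
a forgetful map is injective, so we may always assume $N\ne\varnothing$. We
write
\[
 \xi:\bM_{h-1,N\sqcup\{X,Y\}}\longrightarrow\bM_{h,N}
\]
for the map that glues $X$ to $Y$.

\subsection{Results used}
Put $B_h=\cM_h$ for $h\ge2$ and $B_1=\cM_{1,1}$. Apart from mixed Hodge
theory \cite{De} and standard facts about the Torelli map, we use the
following theorems. The first two are elementary for $h=1$.
\begin{enumerate}[(A)]
\item For every local system $\mathbb L$, we have $H^a_c(B_h,\mathbb L)=0$
for $a<2h-1$. This is dual to Harer's theorem that the mapping class group
has virtual cohomological dimension $4h-5$ \cite{Ha2}.
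\item We have $H^a_c(B_h)=0$ for $a<2h$. The additional degree is dual to the
vanishing of $H^{4h-5}(\cM_h)$ \cite{CFP,MSS}.
\item For $h\ge3$, the class $\kappa_1^{h-2}$ is a multiple of the
hyperelliptic locus in the rational Chow ring of $\cM_h$ \cite{Lo1}. The
class $\kappa_1$ is ample on $\bM_h$ \cite{Co}.
\item For fixed $p$ and large $G$, the group $H^p(\cM_G)$ is spanned by
monomials in the $\kappa$ classes \cite{Ha1,MW}.
\end{enumerate}
A nonzero holomorphic form on a smooth proper Deligne--Mumford stack has
nonzero cohomology class on every dense open substack. Thus (D) gives
$F^p_{G,\varnothing}=0$ for fixed $p>0$ and large $G$.

\subsection{Main theorem and proof strategy}

\begin{thm}\label{thm:main}
For all $g,n$ with $2g-2+n>0$,
\[
 H^0(\bM_{g,n},\Omega^p)=0\qquad\text{for }0<p<\tfrac32\,g.
\]
\end{thm}

In particular, the degree of a nonconstant holomorphic form on $\bM_g$ exceeds
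half the dimension of $\bM_g$. The following consequences are immediate.

\begin{cor}\label{cor:gw}
Put $d=3g-3+n$.
\begin{enumerate}[(i)]
\item A Gromov--Witten class in $H^*(\bM_{g,n})$, for any smooth projective
variety or orbifold, has no component of type $(p,0)$, $(0,p)$, $(d-p,d)$ or
$(d,d-p)$ with $0<p<3g/2$.
\item A family of zero-cycles on $\bM_{g,n}$ over a smooth base of dimension
less than $3g/2$ pulls back every holomorphic form of positive degree to zero.
This applies to the Gromov--Witten zero-cycles of a family of targets.
\end{enumerate}
\end{cor}

\paragraph{\bf Proof strategy.}
We restrict a form to curves with more and more nonseparating nodes and ask how
it depends on the positions of the special points.

Suppose first that it depends on them. A point can slide through a node from
one branch to the other, and this forces the form to involve every node. At the
last stage where any dependence survives, an iterated difference of the form
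vanishes on the next boundary. Its degree is then bounded below by (A)--(C).

Suppose next that it does not depend on them. Then the form descends to the
Satake compactification. The cohomology of that space stabilizes with slope
$2$, so the form extends to arbitrarily large genus. This contradicts (D).

Restriction to the boundary using (A) is the method of \cite{AC}, and (B) was
used in the same way in \cite{BFP}. Evaluating forms on zero-cycles follows
Mumford \cite{Mu}. The repeated restriction is modeled on the Siegel operator,
as in Weissauer's work \cite{We}. The stability argument is an analogue for
curves of the theorem of Charney--Lee \cite{CL}. The new steps are the
sliding argument and the descent to the Satake compactification.

\begin{rmk}
Theorem~\ref{thm:main} falls short of the Levine--Pandharipande conjecture.
It concerns only extreme Hodge types in a range of degrees, and
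Corollary~\ref{cor:gw} uses no property of the target.
\end{rmk}

\subsection{Organization of the paper}
Section~\ref{sec:reduction} reduces Theorem~\ref{thm:main} to three
propositions. Part~\ref{part:bounds} proves the degree bounds, and
Part~\ref{part:cases} treats the two cases described above.
Part~\ref{part:beyond} discusses the limits of the method.

\section{Difference operators and reduction}\label{sec:reduction}

\subsection{Values of a form}
Fix an algebraically closed field $K\supset\C$ of infinite transcendence
degree. A $K$-point of a smooth Deligne--Mumford stack pulls back a $p$-form
to an element of $\Omega^p_{K/\C}$, which we call its \emph{value}. A form is
determined by its values, since we may take generic points of \'etale charts.

Let $D$ be a connected nodal curve over $K$ of arithmetic genus $h$, and let
$x\in D(K)^N$. The points $x_i$ may coincide or lie at nodes. Insert trees of
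rational curves to make them distinct and smooth, and stabilize. The choices
are parametrized by a product of spaces $\bM_{0,r}$, which has no holomorphic
forms of positive degree. Hence every $\omega\in F^p_{h,N}$ has a well-defined
value
\[
 \omega(D;x)\in\Omega^p_{K/\C}.
\]
We extend it multilinearly, so that each $x_i$ may be a zero-cycle on $D$.

\subsection{Active sets}
For $i\in N$, let $i'$ be a new copy of $i$. Forgetting $i'$ and forgetting
$i$ give two maps $\bM_{h,N\sqcup\{i'\}}\to\bM_{h,N}$. Let $\delta_i$ be the
difference of the two pullbacks. For $S\subset N$, put
$\delta_S=\prod_{i\in S}\delta_i$. On values,
\begin{equation}\label{eq:delta}
 (\delta_S\omega)(D;x,x')
 =\omega\bigl(D;\,(x_i-x'_i)_{i\in S},\,(x_j)_{j\notin S}\bigr).
\end{equation}
The form $\delta_S\omega$ changes sign under each swap $i\leftrightarrow i'$,
and $\delta_S$ commutes with $\xi^*$.

We call $S$ \emph{active} for $\omega$ if $\delta_S\omega\ne0$. We call
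$\delta_S\omega$ \emph{symmetric} if it is invariant under all permutations of
the ordered pairs $(i,i')$, $i\in S$. If $h\ge1$, $|N|\ge2$ and
$\delta_i\omega=0$, then $\omega$ is pulled back from
$\bM_{h,N\setminus\{i\}}$, as one sees by restricting it to a section.

\subsection{Reduction to three propositions}
For $\omega\in F^p_{g,N}$ and $0\le k\le g$, let $\omega^{(k)}$ be the form
obtained by applying $\xi^*$ a total of $k$ times. It lives in genus $g-k$.
Its markings are those of $N$ together with $k$ pairs $\{X,Y\}$, which we call
\emph{edges}.

\begin{prop}\label{prop:bounds}
Let $h\ge1$, $\omega\in F^p_{h,N}$ and $S\subset N$. Suppose that
$\eta=\delta_S\omega$ is nonzero and that $\xi^*\eta=0$. Then:
\begin{enumerate}[(i)]
\item $p\ge2h$;
\item $p\ge\frac32h+\frac34|S|$;
\item $p\ge\frac32(h+|S|)$ if $\eta$ is symmetric.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:slide}
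Let $\omega\in F^p_{g,N}$ and $1\le k<g$. Let $S$ be a nonempty active set
for $\omega^{(k)}$ which is maximal under inclusion. Then either $|S|\ge2k$,
or $|S|\ge k$ and $\delta_S\omega^{(k)}$ is symmetric.
\end{prop}

\begin{prop}\label{prop:satake}
Let $g\ge2$, $0<p\le2g-2$ and $\omega\in F^p_{g,N}$. If $\omega^{(1)}$ has no
nonempty active set, then $\omega^{(1)}=0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $0\ne\omega\in F^p_{g,N}$ with $0<p<3g/2$.
Proposition~\ref{prop:bounds}(i), with $S=\varnothing$, gives
$\omega^{(1)}\ne0$. Since there are no $p$-forms in genus zero, we have
$g\ge2$, and therefore $p\le2g-2$. By Proposition~\ref{prop:satake},
$\omega^{(1)}$ has a nonempty active set.

Let $k$ be the largest integer for which $\omega^{(k)}$ has a nonempty active
set, and let $S$ be a maximal one. We have $k<g$ because $\omega^{(g)}=0$.
The choice of $k$ gives
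\[
 \xi^*\delta_S\omega^{(k)}=\delta_S\omega^{(k+1)}=0.
\]
Thus Proposition~\ref{prop:bounds} applies with $h=g-k$. We use (ii) in the
first case of Proposition~\ref{prop:slide} and (iii) in the second. Both give
$p\ge\frac32(h+k)=\frac32g$, a contradiction.
\end{proof}

\part{Degree bounds}\label{part:bounds}

\section{Cuspidal forms}

Throughout this section, $h\ge1$ and $\eta=\delta_S\omega$ is a nonzero form
of degree $p$. We put $m=|S|$, and write $N'$ for the set of markings of
$\eta$.

\subsection{The symbol}
Let $\pi:\cC^{N'}\to B_h$ be the fiber power of the universal curve. For
$h\ge2$, the space $\cM^{\mathrm{rt}}_{h,N'}$ of curves with rational tails
maps properly and birationally to $\cC^{N'}$. Hence $\eta$ defines a
holomorphic form on $\cC^{N'}$. For $h=1$, the same holds after we add one
marking to serve as the origin.

Filter $\Omega^p_{\cC^{N'}}$ by the images of
$\pi^*\Omega^j_{B_h}\otimes\Omega^{p-j}_{\cC^{N'}}$. The \emph{base degree}
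of $\eta$ is the largest $j$ such that $\eta$ lies in the $j$-th step. Its
image in the graded piece, the \emph{symbol}, is a nonzero section of
$\Omega^j_{B_h}\otimes\pi_*\Omega^{p-j}_\pi$. At a curve $C$, the fiber of
$\pi_*\Omega^*_\pi$ is the graded tensor product
\[
 (\C\oplus E)^{\otimes N'},\qquad E=H^0(C,\Omega^1_C),
\]
with $E$ in degree one.

\begin{lem}\label{lem:symbol}
The base degree of $\eta$ is at most $p-m$. If $\eta$ is symmetric, then
$m\le h$.
\end{lem}

\begin{proof}
Fix $i\in S$. The form $\eta$ is the difference of a form pulled back by
forgetting $i'$ and a form pulled back by forgetting $i$. It is therefore
killed by successive contraction with vertical vectors at $i$ and at $i'$.
So, in the two factors indexed by $i$ and $i'$, the symbol has no component in
$E\otimes E$. Since it changes sign under the swap, it lies in
\[
 \{\alpha\otimes1-1\otimes\alpha:\alpha\in E\}\cong E.
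\]
Each pair contributes one to $p-j$, which proves the first assertion.

The $m$ copies of $E$ have odd degree. The invariants under their
permutations therefore form $\Lambda^mE$, which vanishes for $m>h$.
\end{proof}

\subsection{Compact supports}
We call a form \emph{cuspidal} if its pullback to every boundary divisor in
the complement of the rational tails locus is zero. Forgetful pullbacks and
the operators $\delta_i$ preserve this property.

\begin{lem}\label{lem:leray}
If $\eta$ is cuspidal, then $p\ge2h$ and $p\ge2h+m-1$.
\end{lem}

\begin{proof}
The class of $\eta$ vanishes on the normalization of the complement of the
rational tails locus. By \cite[III, 8.2.7]{De}, it vanishes on the complement
itself, so it comes from compactly supported cohomology of that locus. Push
forward to $\cC^{N'}$. It follows that the nonzero class
$[\eta]\in H^p(\cC^{N'})$ lifts to $H^p_c(\cC^{N'})$. By averaging, we may
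choose a lift which changes sign under each of the $m$ swaps.

Consider this isotypic part of the Leray spectral sequence
\[
 E_2^{a,b}=H^a_c(B_h,R^b\pi_*\C)\ \Longrightarrow\ H^{a+b}_c(\cC^{N'}).
\]
Some term with $a+b=p$ is nonzero. The anti-invariant part of
$H^*(C\times C)$ begins in degree one, so $b\ge m$. By (A), $a\ge2h-1$. This
gives the second inequality, and also the first when $b\ge1$. When $b=0$,
the first follows from (B).
\end{proof}

\subsection{The case of equality}

\begin{lem}\label{lem:hyperelliptic}
If $\eta$ is cuspidal and $p=2h+m-1$, then $m\ge h+2$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:leray} gives $m\ge1$. For $i\in N\setminus S$, the form
$\delta_i\eta=\delta_{S\cup\{i\}}\omega$ is cuspidal, and the same lemma shows
that it is zero. Thus $\eta$ descends to a nonzero cuspidal form on
$\bM_{h,2m}$, which we again denote by $\eta$.

Let $\cH\subset\bM_{h,2m}$ be the closure of the locus of smooth double
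covers of $\mathbb P^1$. We claim that $\eta$ restricts nontrivially to $\cH$.
This is clear for $h\le2$, where $\cH$ is the whole space.

Let $h\ge3$, and let $\rho:\bM_{h,2m}\to\bM_h$ be the forgetful map. Choose an
orbifold K\"ahler form $\theta$ on $\bM_h$ representing $\kappa_1$, and an
orbifold K\"ahler form $\Theta$ on $\bM_{h,2m}$. Since
$p+(h-2)+m=\dim\bM_{h,2m}$, we can form
\[
 I=\int_{\bM_{h,2m}}(\sqrt{-1})^{p^2}\,\eta\wedge\bar\eta\wedge
 \rho^*\theta^{h-2}\wedge\Theta^m .
\]
The integrand is nonnegative. It is positive wherever
$\eta\wedge\rho^*\beta\ne0$ for some covector $\beta$ of type $(h-2,0)$. By
Lemma~\ref{lem:symbol}, the base degree $j$ of $\eta$ satisfies
\[
 j+(h-2)\le3h-3=\dim\bM_h,
\]
so such a $\beta$ exists at a general point. Hence $I>0$.

By (C), $\kappa_1^{h-2}$ is a multiple of the closure of the hyperelliptic
locus plus a cycle on the boundary of $\bM_h$. The flat pullback of the latter
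cycle contributes zero to $I$, because $\eta$ is cuspidal. This proves the
claim.

Suppose now that $2m\le2h+3$. Choose $2m$ points $(s_i,t_i)\in\mathbb A^2$
with distinct $s_i$, and a polynomial $f$ of degree at most $2h+2$ with
$f(s_i)=t_i^2$. The conditions on $f$ are independent, so these data form an
affine bundle over an open subset of affine space. The curves $t^2=f(s)$
define a dominant rational map from this rational variety to $\cH$. A
holomorphic form of positive degree vanishes on a unirational substack, which
contradicts the claim. Therefore $2m\ge2h+4$.
\end{proof}

\section{Forms vanishing on the nonseparating boundary}

\begin{proof}[Proof of Proposition~\ref{prop:bounds}]
Put $m=|S|$. We use induction on $h$.

\smallskip
\noindent\emph{The cuspidal case.}
This includes the case $h=1$. Assertion (i) is part of
Lemma~\ref{lem:leray}. Assertion (ii) is clear if $p\ge2h+m$. Otherwise
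$p=2h+m-1$ and $m\ge h+2$ by Lemmas~\ref{lem:leray} and
\ref{lem:hyperelliptic}, so
\[
 p-\tfrac32h-\tfrac34m=\tfrac12h+\tfrac14m-1>0.
\]
If $\eta$ is symmetric, then $m\le h$ by Lemma~\ref{lem:symbol}.
Lemmas~\ref{lem:leray} and \ref{lem:hyperelliptic} then give
$p\ge2h+m\ge\frac32(h+m)$, which is (iii).

\smallskip
\noindent\emph{The remaining case.}
Suppose that $\eta$ is not cuspidal. Since $\xi^*\eta=0$, it has a nonzero
value on a curve $D=D_1\cup D_2$, where $D_1$ and $D_2$ meet in one node and
have genera $h_1,h_2\ge1$. Every zero-cycle of degree zero on $D$ is a sum of
such cycles on $D_1$ and on $D_2$. Expanding \eqref{eq:delta}, we may
therefore assume that $x_i$ and $x'_i$ lie on the same $D_t$ for each
$i\in S$.

This gives a partition $N=N_1\sqcup N_2$. Put $S_t=S\cap N_t$, and let
\[
 \iota:\bM_{h_1,N_1\sqcup\{*\}}\times\bM_{h_2,N_2\sqcup\{*\}}
 \longrightarrow\bM_{h,N}
\]
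be the gluing map. The tensor
$\eta'=(\delta_{S_1}\otimes\delta_{S_2})\,\iota^*\omega$ is nonzero. It is the
pullback of $\eta$ to a boundary divisor, so it is killed by
$\xi^*\otimes1$ and by $1\otimes\xi^*$. If $\eta$ is symmetric, then $\eta'$
is symmetric in each factor.

Let $G_t$ be the graded space of forms of genus $h_t$ which lie in the image
of $\delta_{S_t}$ and are killed by $\xi^*$. In case (iii), we also require
them to be symmetric. These conditions are linear, so
$\eta'\in G_1\otimes G_2$. Hence $G_1$ and $G_2$ contain nonzero forms of
degrees $p_1$ and $p_2$ with $p_1+p_2=p$. The induction hypothesis applies to
both, and each of the three inequalities is additive.
\end{proof}

\part{The two cases}\label{part:cases}

\section{First case: sliding through a node}

Let $\{X,Y\}$ be an edge of $\omega^{(k)}$, and let $U$ be any other marking,
possibly an end of another edge. Fix a curve $D$ and the arguments at all
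remaining markings. Write $f(a,b,c)$ for the value of $\omega^{(k)}$ with
zero-cycles $a,b,c$ at $X,Y,U$.

\begin{lem}\label{lem:slide}
For all zero-cycles $a,b,c$ and all points $x,y\in D(K)$,
\begin{equation}\label{eq:slide}
 f(a,b,c)=f(b,a,c),\qquad f(x,y,x-y)=0.
\end{equation}
\end{lem}

\begin{proof}
Exchanging $X$ and $Y$ does not change the glued curve, which gives the first
identity. Placing $U$ at $X$ and then gluing produces a rational bridge
between $x$ and $y$ which carries $U$. Placing $U$ at $Y$ produces the same
curve. Hence $f(x,y,x)=f(x,y,y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slide}]
In each use of Lemma~\ref{lem:slide}, we put arbitrary cycles of degree zero
at the remaining markings in $S$, and arbitrary points at the remaining
markings outside $S$.

We first show that every edge meets $S$. Suppose that $X,Y\notin S$, and
choose $U\in S$. By maximality, neither $S\cup\{X\}$ nor $S\cup\{Y\}$ is
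active. So, when $c$ has degree zero, $f(x_0,y_0,c)$ does not depend on the
points $x_0$ and $y_0$. By \eqref{eq:slide},
\[
 f(x_0,y_0,x-y)=f(x,y,x-y)=0.
\]
This says that $S$ is not active, a contradiction. Thus $|S|\ge k$.

If every edge is contained in $S$, then $|S|\ge2k$. Otherwise there is an edge
with $X\in S$ and $Y\notin S$. Let $U\in S\setminus\{X\}$. Since
$S\cup\{Y\}$ is not active, $f$ vanishes when all three arguments have degree
zero. Take points $o,x,y$, and put $a=x-o$ and $b=y-o$. Then
\begin{align*}
 f(x,y,x-y)&=f(o,o,a-b)+f(a,o,a-b)+f(o,b,a-b),\\
 f(x,o,x-o)&=f(o,o,a)+f(a,o,a),\\
 f(o,y,o-y)&=-f(o,o,b)-f(o,b,b).
\end{align*}
The three left sides vanish by \eqref{eq:slide}. Subtracting the last two
lines from the first gives
\[
 f(a,o,b)=f(o,b,a)=f(b,o,a).
\]
The cycles $x-o$ generate all cycles of degree zero. Hence
$\delta_S\omega^{(k)}$ is invariant under the transposition of the pairs
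indexed by $X$ and $U$. As $U$ varies, these transpositions generate all
permutations of $S$.
\end{proof}

\section{Second case: descent to the Satake compactification}

Assume the hypotheses of Proposition~\ref{prop:satake}. The value of
$\omega^{(1)}$ on a connected nodal curve $D$ of genus $g-1$ is then
independent of the markings. We denote it by $\phi(D)$.

\subsection{Independence of the gluing}

\begin{lem}\label{lem:exchange}
The value $\phi(D)$ depends only on the components of positive genus of the
normalization of $D$.
\end{lem}

\begin{proof}
Let $D_1$ and $D_2$ have the same components of positive genus. Attaching a
rational tail does not change $\phi$, so we may assume that they have the same
normalization $\widetilde D$. Then $D_t$ is obtained by gluing a set $P_t$ of
pairs of points of $\widetilde D$. The genera agree, so $|P_1|=|P_2|$. By
comparing each curve with a third one glued at general points, we may assume
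that distinct members of $P_1\cup P_2$ are disjoint.

We now use induction on $|P_1\setminus P_2|$. Choose
$b\in P_1\setminus P_2$. There is an $a\in P_2\setminus P_1$ such that gluing
$(P_1\setminus\{b\})\cup\{a\}$ gives a connected curve $D_3$. Indeed, any
$a$ will do if the node $b$ is nonseparating in $D_1$. If it is separating,
take a pair in $P_2$ that joins its two sides.

Gluing $P_1\cup\{a\}$ gives a curve $\widehat D$ of genus $g$ on which both
$a$ and $b$ are nonseparating. Choose any smooth markings $z$ on it.
Normalizing at $a$ and at $b$, respectively, gives
\[
 \phi(D_1)=\omega(\widehat D;z)=\phi(D_3).
\]
The induction hypothesis gives $\phi(D_3)=\phi(D_2)$.
\end{proof}

\subsection{Stability}
Fix $G\ge g$. Sending a curve to the Jacobian of its normalization defines a
morphism from $\bM_G$ to the Satake compactification of $A_G$ \cite{Na}. Let
$\cS$ be its image. Let $\cS'\subset\cS$ be the closed subset of abelian
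varieties of dimension at most $g-1$. By the Torelli theorem and the unique
decomposition of principally polarized abelian varieties, two curves have the
same image exactly when their normalizations have the same components of
positive genus.

\begin{lem}\label{lem:stable}
The restriction $H^p(\cS)\to H^p(\cS')$ is surjective for $p\le2g-2$.
\end{lem}

\begin{proof}
Let $\lambda=(h_1,\dots,h_s)$ be a partition with $|\lambda|\le G$. Let
$T_\lambda\subset\cS$ consist of the products of Jacobians of smooth curves of
genera $h_1,\dots,h_s$. These sets partition $\cS$.

Write $M_h\subset\overline M_h$ for the coarse spaces of $B_h$ and its
compactification by stable curves. Attaching curves to a fixed nodal curve
with rational components induces a continuous map
$\prod_i\overline M_{h_i}\to\cS$. At a boundary point, either the total
geometric genus drops or the number of components of positive genus
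increases. The preimage of $T_\lambda$ is therefore $\prod_iM_{h_i}$. It
follows that the $T_\lambda$ form a stratification, and that $T_\lambda$ is
homeomorphic to the quotient of $\prod_iM_{h_i}$ by the permutations of equal
parts.

By (B) and the K\"unneth formula, $H^a_c(T_\lambda)=0$ for $a<2|\lambda|$.
The strata of $\cS\setminus\cS'$ have $|\lambda|\ge g$. Hence
$H^{p+1}_c(\cS\setminus\cS')=0$, and the exact sequence of the pair gives the
result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:satake}]
By (D), we can choose $G\ge g$ with $F^p_{G,\varnothing}=0$. Let $Y_0$ be a
smooth projective variety mapping onto $\bM_{g-1,2(G-g+1)}$. Gluing the
markings in pairs gives a map $Y_0\to\bM_G$ whose image in $\cS$ is $\cS'$.
The form $\omega^{(1)}$ descends to $\bM_{g-1,1}$, so it defines a holomorphic
form $\zeta$ on $Y_0$ with values $\phi(D)$. It suffices to prove that
$\zeta=0$.

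Extend $Y_0\to\cS'$ to a hypercovering $Y_\bullet$ by smooth projective
varieties. The weight spectral sequence \cite[III, \S8]{De} gives
\[
 \Gr^W_pH^p(\cS')
 =\ker\bigl(d_0^*-d_1^*:H^p(Y_0)\to H^p(Y_1)\bigr).
\]
The two images of a $K$-point of $Y_1$ lie over the same point of $\cS'$.
Lemma~\ref{lem:exchange} therefore gives $d_0^*\zeta=d_1^*\zeta$. So $\zeta$
comes from a class of type $(p,0)$ in $\Gr^W_pH^p(\cS')$.

By Lemma~\ref{lem:stable} and strictness of morphisms of mixed Hodge
structures, this class lifts to a class of type $(p,0)$ in
$\Gr^W_pH^p(\cS)$. The image of the lift in $H^p(\bM_G)$ is a holomorphic form
whose pullback to $Y_0$ is $\zeta$. It is zero by the choice of $G$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\part{Limits of the method}\label{part:beyond}

\begin{enumerate}
\item We do not know whether the slope $3/2$ is optimal.
Propositions~\ref{prop:bounds}(i) and \ref{prop:satake} hold with slope $2$.
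The case that forces $3/2$ is a symmetric form with one active end on each
edge and $k=h$.

\item The proof uses $F_{0,N}=\C$ to define values and to slide points. This
has no counterpart for classes of type $(p,q)$ with $p,q>0$, and we prove
nothing about them.

\item In degrees where holomorphic forms exist, the axioms of a cohomological
field theory do not exclude them \cite{PZ}. Excluding them from all
Gromov--Witten classes will require information about the target.
\end{enumerate}

\end{document}
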